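\documentclass[]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}

\title{Promise Graph Coloring with Polynomially Many Colors\\ is not NP-Hard unless NP $=$ RP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algdef}[theorem]{Algorithmic Definition}
\newtheorem{problem}{Problem}[section]
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\IR}{\mathbb{R}}
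\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Color}{\operatorname{Color}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\RP}{\mathrm{RP}}

\begin{document}

\maketitle

\begin{abstract}
Coloring a 3-colorable graph with any constant number of colors was recently shown to be NP-hard, and so was every nontrivial promise graph coloring problem with a fixed target. We prove that this hardness cannot reach a polynomial number of colors: if it is NP-hard to color $k$-colorable $n$-vertex graphs with $n^\eps$ colors, for any constants $k$ and $\eps>0$, then $\NP=\RP$.

The reason is that the problem reduces to much smaller instances of SAT. For all $k$ and $\eps,\delta>0$, we find such a coloring in randomized polynomial time with SAT queries of length at most $n^\delta$. The same holds for finding an independent set of size $n^{1-\eps}$ in a graph that has one of linear size. Hence, unless $\NP=\RP$, SAT has no PCP with logarithmic randomness, constantly many free bits and polynomially small soundness error.
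\end{abstract}

\tableofcontents

\subsection*{AI disclosure}
The results were obtained and the text was written by an AI system. Ideas taken from earlier work are credited in Section~\ref{Section_Previous}.

\section{Introduction}
Suppose that a graph $K$ on $n$ vertices is promised to be 3-colorable, and we may use more than three colors to color it. Two ranges of this problem have received the most attention.
\begin{enumerate}
	\item With a constant number of colors, the problem is NP-hard \cite{FMW26,OAI26}. Meyer \cite{Mey26} shows that it stays NP-hard when $K$ is promised to map homomorphically to any fixed loopless non-bipartite graph $G$. This settles a conjecture of Brakensiek and Guruswami \cite{BG18}.
	\item With $n^\eps$ colors, the problem can be solved in polynomial time if $\eps$ is large enough. The exponent has dropped from $1/2$ in \cite{Wig83} to $0.1537$ in \cite{DKYY26}.
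\end{enumerate}
The natural question is whether NP-hardness extends from the first range into the second, for some small $\eps>0$. Polynomial factors are indeed NP-hard when the chromatic number of the positive instances may grow with $n$ \cite{LY94,FK98,Zuc07}. We study the question for every fixed promise.

\begin{problem}[Polynomial Promise Graph Coloring]\label{ProblemMain}
	The parameters are a finite graph $G$ without loops and a number $\eps>0$.
	\begin{description}
		\item[Input:] A graph $K$ on $n$ vertices
		\item[Output: Yes] if $K$ maps homomorphically to $G$
		\item[Output: No] if the chromatic number of $K$ exceeds $\max(|V(G)|,n^\eps)$
	\end{description}
	Any answer is allowed for the remaining inputs. The \emph{search version} asks for a proper coloring of a positive instance with at most $\max(|V(G)|,n^\eps)$ colors.
\end{problem}

The answer is negative for all parameters.

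\begin{theorem}\label{TheoremMain}
	Assume $\NP\ne\RP$. Then there are no $G$ and $\eps>0$ for which polynomial promise graph coloring is NP-hard. This remains true for the search version and for randomized polynomial-time Turing reductions.
\end{theorem}

The usual evidence that a problem is not NP-hard, short of an efficient algorithm, rests on a stronger hypothesis. A protocol for the complement needs a non-collapsing polynomial hierarchy, and a subexponential algorithm needs a time lower bound such as the exponential time hypothesis. Theorem~\ref{TheoremMain} only assumes that SAT has no randomized polynomial-time algorithm. For randomized reductions this assumption is also necessary, since every problem is NP-hard under them if $\NP=\RP$. The theorem follows from a reduction that shrinks the instance by an arbitrary power.

\begin{theorem}\label{TheoremShort}
	For all $k\in\IN$ and $\eps,\delta>0$ there is a randomized polynomial-time algorithm with a SAT oracle that has the following property. Given a $k$-colorable graph on $n$ vertices, with $n$ sufficiently large, it asks only queries of length at most $n^\delta$, and with probability at least $1-n^{-2}$ it returns a proper coloring with at most $n^\eps$ colors.
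\end{theorem}

By \cite{Mey26}, the oracle can be replaced by any fixed nontrivial promise graph coloring problem. So coloring large graphs with $n^\eps$ colors reduces to coloring graphs on $n^\delta$ vertices with constantly many colors.

We do not remove the oracle. Deguchi, Kawarabayashi, Yoneda and Yoneda conjecture that 3-colorable graphs can be colored with $O(n^\eps)$ colors in polynomial time \cite[Conjecture 47]{DKYY26}, and we leave this open. Assuming $\NP\ne\RP$, each case of Problem~\ref{ProblemMain} either has a randomized polynomial-time algorithm or is of intermediate complexity.

\subsection{Proof Overview}\label{Section_Overview}
Section~\ref{Section_Preliminaries} fixes notation, explains why short queries rule out NP-hardness, and proves a Ramsey-type lemma on monotone set functions. Section~\ref{Section_Reduction} describes the algorithm and its constants. Section~\ref{Section_Correctness} analyzes it. The steps are shown in Figure~\ref{Figure_Overview}.

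\begin{figure}[ht]
	\centering
	\begin{tikzpicture}
		\node[draw,align=center,text width=125] (A) at (0,2.4) {Color all edges properly\\ with $n^\eps$ colors};
		\node[draw,align=center,text width=125] (B) at (7,2.4) {Color most edges properly in a weighted graph with few large eigenvalues};
		\node[draw,align=center,text width=125] (C) at (7,0) {Minimize a quadratic form on a zonotope of small dimension};
		\node[draw,align=center,text width=125] (D) at (0,0) {SAT instances\\ of length $n^\delta$};
		\draw[->] (A) edge node[above]{recursion} (B) (B) edge (C) (C) edge node[above]{sampling} (D);
	\end{tikzpicture}
	\caption{The chain of reductions}
	\label{Figure_Overview}
\end{figure}

Let $Q\approx n^{1/d}$ for a large constant $d$. To color a vertex set $W$, we reduce to subsets that are smaller by a factor $Q$, which we call cells. The recursion therefore has depth $d$. One level works as follows.
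\begin{itemize}
	\item Put any weights on the edges. Either we find a partition into cells with a constant fraction of the weight inside the cells, or most of the weighted graph has only $Q^{O(1)}$ large eigenvalues (Section~\ref{Section_Eigen}).
	\item In the second case, nearly independent sets correspond to points of a zonotope of dimension $Q^{O(1)}$. A sample of $Q^{O(1)}$ generators approximates this zonotope, so a short SAT query can search it. This gives a coloring with $c$ colors and monochromatic weight at most $c^{-M}$, for any constant $M$ we like (Section~\ref{Section_Oracle}).
	\item We repeat this while updating the weights. The result is a coloring with $n^{O(1/M)}$ colors and a list of $L=O(\log n)$ partitions. Every monochromatic edge lies inside a cell in a constant fraction of these partitions (Section~\ref{Section_Reweighting}).
	\item We cannot recurse on all $L$ partitions and take the product of the colorings. Even two colors per cell would give $2^L$ colors, which can exceed $n$. The Ramsey-type lemma, combined with hashing, splits $W$ into few classes such that a \emph{bounded} number $r$ of the partitions suffices in each class (Section~\ref{Section_Hashing}).
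	\item We color the cells recursively with $n^{\eps/(3r)}$ colors. The bound on $r$ is enormous, but the depth $d$ does not depend on it, so the constants can be chosen level by level (Section~\ref{Section_Combined}).
\end{itemize}

\subsection{Some Previous Results}\label{Section_Previous}
Coloring 3-colorable graphs was proved NP-hard for four colors in \cite{KLS00}, for five in \cite{BBKO21}, and for every constant in \cite{FMW26,OAI26}. The extension to all non-bipartite promises is in \cite{Mey26}, which also reports independent proofs by Zhou and by Brakensiek, Guruswami, Kozik and Ren.

Polynomial-time algorithms go back to Wigderson \cite{Wig83}, Blum \cite{Blu94} and Karger, Motwani and Sudan \cite{KMS98}. Recent exponents include $0.19539$ \cite{BHL26}, $0.1751$ \cite{NT26}, $4/23$ \cite{Ana26} and $0.1537$ \cite{DKYY26}. Trade-offs between exponential running time and the number of colors are studied in \cite{BCLNN19,GJ24}.

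The closest work in technique is the following. Arora, Barak and Steurer \cite{ABS15} show that a graph with many large eigenvalues has a small non-expanding set, and Steurer \cite{Ste10} treats expansion close to one. Our Lemma~\ref{Lemma_Eigen} is a weighted version of their trace argument. Searching the span of a few eigenvectors is the method of \cite{Kol11,ABS15}. Coloring graphs with few large eigenvalues is studied by Arora and Ge \cite{AG11} and Hsieh \cite{Hsi25}; see also \cite{BRS11}. Those decompositions discard a constant fraction of the edges, and those searches take time exponential in the number of eigenvalues. We have to handle every edge, and we have to turn the search into a small SAT instance.

Several other ingredients are borrowed. Sampling the generators of a zonotope is the empirical method of \cite{BLM89}. The weight updates are those of boosting \cite{FS97}. The hashing step is random binning in the style of Slepian and Wolf \cite{SW73}. The choice of scales in Lemma~\ref{Lemma_Ramsey} follows the pattern of strong regularity \cite{AFKS00}. Lemma~\ref{Lemma_Self} is a standard downward self-reduction; compare \cite{AK10}.

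\section{Preliminaries}\label{Section_Preliminaries}
\subsection{General Notions}
We write $[n]=\{1,\dots,n\}$ and $\IN=\{0,1,\dots\}$. An unmarked norm on $\IR^D$ is Euclidean. We use the Chernoff and Hoeffding bounds, Cauchy's interlacing theorem, and these standard facts.
\begin{enumerate}
	\item For $0<\gamma\le1$, the unit sphere in dimension at most $D$ has a $\gamma$-net with at most $(3/\gamma)^D$ points.
	\item The \emph{support function} of a compact convex set $Z$ is $h_Z(\theta)=\max_{z\in Z}\langle\theta,z\rangle$. The Hausdorff distance of two such sets is $\max_{\|\theta\|=1}|h_Z(\theta)-h_{Z'}(\theta)|$.
	\item The eigenvalues of a symmetric matrix and an orthonormal eigenbasis can be approximated to polynomially many bits in polynomial time \cite{PC99}. Convex quadratic programs can be solved in polynomial time \cite{KTK80}.
	\item For $q\le n$ there is an explicit family $\mathcal H_q$ of $O(n^2)$ maps $[n]\to[q]$ such that any two distinct points collide under at most a $1/q$ fraction of the maps \cite{CW79}.
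\end{enumerate}

\subsection{Graph Coloring}
All graphs are finite, undirected and loopless. A \emph{coloring} is any map on the vertices. It is \emph{proper} if no edge is monochromatic. We write $K[W]$ for the subgraph induced on $W$. A graph that maps homomorphically to $G$ is $|V(G)|$-colorable, so it is enough to study $k$-colorable graphs.

\begin{definition}
	A \emph{$k$-obstruction} in $K[W]$ is a probability measure $\mu$ on $W$ with $\mu(I)<1/k$ for every independent set $I\subseteq W$.
\end{definition}
A $k$-colorable graph has no $k$-obstruction. A $k$-obstruction in an induced subgraph is also one in the whole graph.

A \emph{weighting} of $K[W]$ assigns integers in $[0,2n]$, not all zero, to its edges. Here $n=|V(K)|$. We normalize it to a symmetric function $w\colon W^2\to[0,1]$ with total sum $1$ that vanishes outside the edges. Set
$$
w(X,Y)=\sum_{u\in X,\,v\in Y}w(u,v),\qquad \pi(X)=w(X,W).
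$$
Then $w(X,X)$ is the fraction of the weight that lies inside $X$.

For a nonempty set $Y$ of vertices with $\pi(v)>0$, let $P_Y$ be the $Y\times Y$ matrix with entries $w(u,v)/\pi(u)$. Its row sums are at most $1$. It is self-adjoint with norm at most $1$ on $L^2(Y,\pi)$, and $\langle f,P_Yg\rangle=\sum_{u,v\in Y}w(u,v)f(u)g(v)$.

\subsection{Short Queries}
By a \emph{problem} we mean a promise decision problem, or a promise search problem whose solutions can be checked in polynomial time. In both cases, repetition reduces the error of a randomized algorithm.

\begin{definition}
	A problem \emph{has short queries} if, for every $\delta>0$, a randomized polynomial-time algorithm solves it with error at most $1/3$ and asks only SAT queries of length at most $N^\delta$ on inputs of length $N$.
\end{definition}

\begin{lemma}\label{Lemma_Self}
	If a problem has short queries and is NP-hard under randomized polynomial-time Turing reductions, then $\NP=\RP$.
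\end{lemma}
\begin{proof}
	Take a reduction from SAT with running time $N^a$ and error at most $1/12$. Answer its questions with the algorithm for $\delta=1/(2a)$, repeated $O(\log N)$ times, and answer repeated questions identically. This decides SAT in time $N^{b}$ for some constant $b$, with error at most $1/6$ and with SAT queries of length at most $\sqrt N$.

	Now answer each of these queries by a majority vote of $O(\log N)$ recursive runs, and use exhaustive search below a constant length. By induction, the error is at most $1/3$. The running time satisfies $T(N)\le N^{b+1}T(\sqrt N)$ for large $N$, so $T(N)=O(N^{2b+2})$. Thus $\NP\subseteq\mathrm{BPP}$, which implies $\NP=\RP$ \cite{Ko82}.
\end{proof}

\subsection{A Ramsey-Type Lemma}
In the next lemma, think of $\iota(S)$ as the information contained in a set $S$ of coordinates. The lemma finds one short tuple $R$ such that \emph{every} dense set $A$ nearly determines a constant fraction of $R$, even if $A$ contains no entry of $R$. For $R=(\omega_1,\dots,\omega_r)$ and $T\subseteq[r]$, write $R_T=\{\omega_i\mid i\in T\}$.

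\begin{lemma}\label{Lemma_Ramsey}
	For all $p,\eta\in(0,1]$ there is an integer $r^*=r^*(p,\eta)$ with the following property. Let $\Omega$ be a finite nonempty set, and let $\iota$ be a monotone map from the subsets of $\Omega$ to $[0,1]$. Then there is a tuple $R\in\Omega^r$ with $1\le r\le r^*$ such that, for every $A\subseteq\Omega$ with $|A|\ge p|\Omega|$, there are $S\subseteq A$ and $T\subseteq[r]$ with
	$$
	|S|\le r^*,\qquad |T|\ge pr/2,\qquad \iota(S\cup R_T)\le\iota(S)+\eta.
	$$
\end{lemma}
It is essential that the fraction $p/2$ does not depend on $\eta$.

We prepare the proof with two claims. Call $A\subseteq \Omega$ \emph{dense} if $|A|\ge p|\Omega|$. Let $h=\lfloor1/\eta\rfloor+1$, and let $X_s$ be the set of values of $s$ independent uniform elements of $\Omega$. For $0\le i\le h$, define
$$
\sigma_i(A)=\min\{s\in\IN\mid \Pr[\iota(X_s\cap A)\ge i\eta]\ge1/2\}\in\IN\cup\{\infty\}.
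$$
The probability is nondecreasing in $s$. We have $\sigma_0(A)=0$ and $\sigma_h(A)=\infty$. Call $A$ and $B$ \emph{$(i,s)$-linked} if
$$
\Pr[\iota(X_s\cap A\cap B)\ge i\eta]\ge2^{-s-3}.
$$

\begin{claim}\label{Claim_Representatives}
	For all $i<h$ and $s\in\IN$ there is a family $\mathcal B(i,s)$ of fewer than $2^{s+2}$ dense sets such that every dense $A$ with $\sigma_i(A)\le s$ is $(i,s)$-linked to some $B\in\mathcal B(i,s)$ with $\sigma_{i+1}(B)\ge\sigma_{i+1}(A)$.
\end{claim}
\begin{proof}
	Go through the dense sets with $\sigma_i\le s$ in order of nonincreasing $\sigma_{i+1}$. Keep a set if it is not linked to any set kept before. Each of these sets is linked to itself, so only the size bound needs proof.

	Consider any $2^{s+2}$ sets $A_j$ with $\sigma_i(A_j)\le s$. Let $Z$ be the number of indices $j$ with $\iota(X_s\cap A_j)\ge i\eta$. The expectation of $Z$ is at least $2^{s+1}$. Since $X_s$ has at most $2^s$ subsets, at least $Z-2^s$ pairs of these indices satisfy $X_s\cap A_j=X_s\cap A_{j'}$. So the expected number of such pairs is at least $2^s$. There are fewer than $2^{2s+3}$ pairs in total, so one of them occurs with probability at least $2^{-s-3}$. That pair is linked. Hence fewer than $2^{s+2}$ sets are kept.
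\end{proof}

Define
$$
r(s)=\left\lceil\frac8p\ln(h2^{s+4})\right\rceil,\qquad m(s)=h2^{2s+7},\qquad F(s)=m(s)\,(s+r(s)).
$$

\begin{claim}\label{Claim_Scales}
	There are integers $0=s_0\le s_1\le\dots\le s_h$, with $F(s_h)$ bounded in terms of $p$ and $\eta$ alone, such that
	\begin{equation}\label{eq_gap}
		\sigma_{j+1}(B)\le s_{j+1}\quad\text{or}\quad\sigma_{j+1}(B)>F(s_h)
		\qquad\text{for all }B\in\mathcal B(j,s_j)
	\end{equation}
	holds for every $j<h$.
\end{claim}
\begin{proof}
	By downward induction on $i$, we construct functions $\Phi_i$ that depend only on $p$ and $\eta$, satisfy $\Phi_i(s)\ge s$, and have the following property. Every value $s_i$ extends to a sequence $s_i\le\dots\le s_h$ with $F(s_h)\le\Phi_i(s_i)$ that satisfies \eqref{eq_gap} for $i\le j<h$.

	Take $\Phi_h=F$. For $i<h$, set $t_0=s_i$ and $t_{a+1}=\Phi_{i+1}(t_a)$, and let $\Phi_i(s_i)=t_{2^{s_i+2}}$. The $2^{s_i+2}$ intervals $(t_a,t_{a+1}]$ with $a<2^{s_i+2}$ are disjoint. By Claim~\ref{Claim_Representatives}, one of them contains no value $\sigma_{i+1}(B)$ with $B\in\mathcal B(i,s_i)$. Set $s_{i+1}=t_a$ for this $a$ and extend by induction. Then $F(s_h)\le t_{a+1}\le\Phi_i(s_i)$, so \eqref{eq_gap} also holds for $j=i$.

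	The claim follows with the bound $\Phi_0(0)$.
\end{proof}

\begin{proofof}{Lemma~\ref{Lemma_Ramsey}}
	Let $r^*=\Phi_0(0)$ and take the sequence from Claim~\ref{Claim_Scales}. Write $s=s_h$, $r=r(s)$ and $m=m(s)$. Both $r$ and $s$ are at most $F(s)\le r^*$. Call a pair $(i,B)$ \emph{saturated} if $i<h$, $B\in\mathcal B(i,s_i)$ and $\sigma_{i+1}(B)>F(s)$. There are fewer than $h2^{s+2}$ saturated pairs.

	Choose $R=(\omega_1,\dots,\omega_r)$ uniformly from $\Omega^r$. We want every saturated pair $(i,B)$ to satisfy
	\begin{align}
		|\{j\in[r]\mid\omega_j\in B\}|&\ge pr/2,\label{eq_hit}\\
		\Pr_{X_{s_i}}\bigl[\iota((X_{s_i}\cup R_{[r]})\cap B)\ge(i+1)\eta\bigr]&<2^{-s-3}.\label{eq_low}
	\end{align}
	By the Chernoff bound, \eqref{eq_hit} fails with probability at most $e^{-pr/8}\le1/(h2^{s+4})$.

	For \eqref{eq_low}, let $\beta=\Pr[\iota(X_{s+r}\cap B)\ge(i+1)\eta]$. The set $X_{F(s)}$ is a union of $m$ independent copies of $X_{s+r}$. Since $\iota$ is monotone and $\sigma_{i+1}(B)>F(s)$, we get $(1-\beta)^m>1/2$, and so $\beta<1/m$. The left side of \eqref{eq_low} has expectation at most $\beta$. By Markov's inequality, \eqref{eq_low} fails with probability at most $2^{s+3}/m=1/(h2^{s+4})$.

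	All failure probabilities add up to at most $1/2$. Fix a tuple $R$ for which nothing fails.

	Let $A$ be dense, and let $i$ be minimal with $\sigma_{i+1}(A)>s_{i+1}$. This index exists because $\sigma_h(A)=\infty$, and it satisfies $\sigma_i(A)\le s_i$. Claim~\ref{Claim_Representatives} gives a set $B\in\mathcal B(i,s_i)$ that is $(i,s_i)$-linked to $A$ and has $\sigma_{i+1}(B)>s_{i+1}$. By \eqref{eq_gap}, the pair $(i,B)$ is saturated. The linking event has probability at least $2^{-s-3}$. Comparing with \eqref{eq_low}, we find an outcome $X$ of $X_{s_i}$ with
	$$
	\iota(X\cap A\cap B)\ge i\eta\qquad\text{and}\qquad\iota((X\cup R_{[r]})\cap B)<(i+1)\eta.
	$$
	Take $S=X\cap A\cap B$ and $T=\{j\mid\omega_j\in B\}$. Then $S\cup R_T\subseteq(X\cup R_{[r]})\cap B$, and all three inequalities follow.
\end{proofof}

\section{Reduction}\label{Section_Reduction}
We construct the algorithm in a form that needs no promise.

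\begin{theorem}\label{TheoremReduction}
	For all integers $k\ge1$ and all $\eps,\delta>0$ there is a randomized polynomial-time algorithm with a SAT oracle that has the following property. Given a graph $K$ on $n$ vertices, with $n$ sufficiently large, and a set $W\subseteq V(K)$, it asks only queries of length at most $n^\delta$. With probability at least $1-n^{-2}$, it returns
	\begin{enumerate}
		\item a proper coloring of $K[W]$ with at most $n^\eps$ colors, or
		\item a $k$-obstruction in $K[W]$.
	\end{enumerate}
\end{theorem}
This section describes the algorithm. That all of its steps can be carried out is part of the proof in Section~\ref{Section_Correctness}.

\subsection{Constants}
We may assume that $\eps\le1$ is rational. Let $C_0$ be the absolute constant from Lemma~\ref{Lemma_Oracle}.

\begin{algdef}\label{algdef_constants}
	Set $d=\lceil2C_0/\delta\rceil$ and $\eps_d=\eps$. For $j=d,d-1,\dots,1$, choose the following constants in this order.
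	\begin{enumerate}
		\item Set $M_j=\lceil10/\eps_j\rceil$.
		\item Choose a rational $\lambda_j\in(0,1/(12k)]$ so small that $c_j=\lceil4k\ln(1/\lambda_j)\rceil+1$ satisfies $100k\lambda_j\le c_j^{-M_j}$.
		\item Set $\rho_j=\lambda_j^{4d}/4$ and $p_j=\lambda_j\rho_j/7$.
		\item Set $\eta_j=\eps_jp_j/24$.
		\item Set $r_j=r^*(p_j,\eta_j)$ as in Lemma~\ref{Lemma_Ramsey}.
		\item Set $\eps_{j-1}=\eps_j/(3r_j)$.
	\end{enumerate}
\end{algdef}
These constants depend only on $k$, $\eps$ and $\delta$. From now on, $n$ is large in terms of all of them, and
$$
Q=\lceil n^{1/d}\rceil.
$$
Note that $Q^d\ge n$ and $Q^{C_0}\le n^\delta$.

The main procedure $\Color(W,j)$ takes a level $j\le d$ and a set $W$ with $|W|\le Q^j$. Its subroutines are defined for a fixed level $j\ge1$, and we drop the index from $M,\lambda,c,\rho,p,\eta$. A \emph{fine partition} is a partition of $W$ into sets of size at most $Q^{j-1}$, its \emph{cells}. As soon as any subroutine reports an obstruction, the whole algorithm stops and returns it.

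\subsection{One Weighting}
Fix a weighting of $K[W]$. Let $\ell$ be the largest even integer with $\lambda^{-\ell}\le Q$.

\begin{algdef}[Removing Cells]\label{algdef_cells}
	Start with $U=\{v\in W\mid\pi(v)>0\}$. For $u\in U$ and $0\le i\le\ell$, let
	$$
	B_i(u)=\{v\in U\mid (P_U)^i(u,v)>2Q^{1-j}\}.
	$$
	For each $u\in U$ and $i<\ell$, take $Y=B_i(u)\cup B_{i+1}(u)$. As long as the current set $Y$ contains a vertex $v$ with $w(\{v\},Y)<\rho\pi(v)$, delete $v$ from $Y$.

	If a nonempty set remains for some $u$ and $i$, declare it a cell, remove it from $U$, and repeat with the smaller set $U$. Otherwise stop. The functions $w$ and $\pi$ are never changed.
\end{algdef}

The next step is the only one that uses randomness or the oracle.

\begin{algdef}[Oracle Step]\label{algdef_oracle}
	The input is a nonempty subset $Y$ of the final set $U$. Let $\mu=\pi/\pi(Y)$ on $Y$, let $D=Q^3$ and let $t=D^4$.
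	\begin{enumerate}
		\item Let $\xi_1,\dots,\xi_e$ be the eigenvalues of $P_Y$ with absolute value greater than $\lambda$. Let $\varphi_1,\dots,\varphi_e$ be corresponding eigenfunctions, orthonormal in $L^2(Y,\mu)$. For $v\in Y$, set
		$$
		a_v=\mu(v)\,(1,\varphi_1(v),\dots,\varphi_e(v))\in\IR^{\{0,\dots,e\}}.
		$$
		Replace the entries of the $a_v$ and the numbers $\xi_i$ by multiples of $n^{-10}$ within distance $n^{-10}$, keeping $|\xi_i|\le1$. Define
		$$
		z(x)=\sum_{v\in Y}x_va_v\quad\text{for }x\in[0,1]^Y,\qquad \psi(z)=\sum_{i=1}^e\xi_iz_i^2.
		$$
		\item Let $\Lambda=\sum_v\|a_v\|_1$. Sample vectors $b_1,\dots,b_t$ independently: pick $v$ with probability $\|a_v\|_1/\Lambda$ and take $\Lambda a_v/(t\|a_v\|_1)$.
		\item Use the oracle to find a subset sum $z'$ of $b_1,\dots,b_t$ with
		\begin{equation}\label{eq_query}
			z'_0\ge1/k-3\lambda\qquad\text{and}\qquad\psi(z')\le12\lambda.
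		\end{equation}
		If there is none, report $\mu$ as an obstruction.
		\item Find $x\in[0,1]^Y$ with $\|z(x)-z'\|\le2\lambda$ by convex quadratic programming. Abort if there is none.
		\item The function
		$$
		J(x)=\sum_{v\in Y}\mu(v)x_v-\frac{\langle x,P_Yx\rangle_\mu}{96k\lambda}
		$$
		is affine in each coordinate, since $K$ has no loops. Round the coordinates of $x$ to $0$ or $1$, one at a time, without decreasing $J$. Return the resulting set $X\subseteq Y$.
	\end{enumerate}
\end{algdef}

\begin{algdef}[One Round]\label{algdef_round}
	Run Definition~\ref{algdef_cells}.
	\begin{enumerate}
		\item If the removed cells have total $\pi$-measure at least $\lambda$, add all other vertices of $W$ as singletons and return this partition.
		\item Otherwise start with $Y=U$. Repeat $c-1$ times, or until $Y$ is empty: apply Definition~\ref{algdef_oracle} to $Y$, give the returned set $X$ a new color, and remove $X$ from $Y$. Give all uncolored vertices of $W$ one further color and return this coloring.
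	\end{enumerate}
\end{algdef}

\subsection{All Edges}
\begin{algdef}[Reweighting]\label{algdef_reweight}
	Let $b=\lceil\log_2n\rceil$. At the start, every edge of $K[W]$ has weight $2^b$. While some edge has positive weight, run Definition~\ref{algdef_round} and update the weights as follows.
	\begin{enumerate}
		\item After a partition, halve the weight of every edge inside a cell. A weight that reaches $1$ is set to $0$.
		\item After a coloring, set the weight of every properly colored edge to $0$.
	\end{enumerate}
	Return the list of all $L$ partitions and the product $f$ of all colorings.
\end{algdef}

Number the cells of each partition by elements of $[n]$. For $\omega\in[L]$, let $v_\omega$ be the number of the cell that contains $v$ in partition $\omega$. So every vertex becomes a word of length $L$. For $S\subseteq[L]$, define
$$
N_v(S)=\{x\in W\mid x_\omega=v_\omega\text{ for all }\omega\in S\},\qquad
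\iota_v(S)=1-\log_n|N_v(S)|.
$$
The map $\iota_v$ is monotone with values in $[0,1]$.

\begin{algdef}[Hashing]\label{algdef_hash}
	Assume $L\ge1$. For each $v\in W$, find by exhaustive search a tuple $R(v)$ as in Lemma~\ref{Lemma_Ramsey}, applied to $\iota_v$ on $\Omega=[L]$ with the parameters $p$ and $\eta$. Treat each tuple $R=(\omega_1,\dots,\omega_r)$ separately, and set $q=\lceil n^{\eps_j/(6r)}\rceil$.

	The \emph{list} of a vertex $u$ with $R(u)=R$ consists of all pairs $(T,y)$ with $T\subseteq[r]$, $|T|\ge pr/2$ and $y\in[n]^T$ for which some $S\subseteq[L]$ with $|S|\le r_j$ satisfies
	\begin{equation}\label{eq_list}
		|\{x\in N_u(S)\mid x_{\omega_i}=y_i\text{ for all }i\in T\}|\ge n^{-\eta}|N_u(S)|.
	\end{equation}
	Call $u$ \emph{safe} for $(g_1,\dots,g_r)\in\mathcal H_q^r$ if its list contains no pair $(T,y)$ with
	\begin{equation}\label{eq_collision}
		y_i\ne u_{\omega_i}\quad\text{and}\quad g_i(y_i)=g_i(u_{\omega_i})\qquad\text{for all }i\in T.
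	\end{equation}

	Find $(g_1,\dots,g_r)$ for which at least half of the unprocessed vertices with tuple $R$ are safe. These safe vertices form a \emph{batch}. Repeat until none is left. The \emph{class} of $u$ consists of $R$, the index of its batch, and the vector $(g_i(u_{\omega_i}))_{i\in[r]}$ for the maps of that batch.
\end{algdef}

\begin{algdef}[The Procedure $\Color(W,j)$]\label{algdef_color}
	If $j=0$, then $|W|\le1$ and one color suffices. Otherwise run Definition~\ref{algdef_reweight}. If $L=0$, return $f$.

	If $L\ge1$, run Definition~\ref{algdef_hash}, and call $\Color(C,j-1)$ for every cell $C$ of every partition. Let $f_\omega(v)$ be the color that $v$ receives in its cell of partition $\omega$, where each call numbers its colors $1,2,\dots$. A vertex $v$ with $R(v)=(\omega_1,\dots,\omega_r)$ gets the color
	$$
	\bigl(f(v),\ \text{class of }v,\ f_{\omega_1}(v),\dots,f_{\omega_r}(v)\bigr).
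	$$
\end{algdef}

\section{Correctness}\label{Section_Correctness}
We analyze the subroutines in the order of their definition and then derive Theorems~\ref{TheoremReduction}, \ref{TheoremShort} and~\ref{TheoremMain}.

\subsection{Few Large Eigenvalues}\label{Section_Eigen}
\begin{lemma}\label{Lemma_Eigen}
	Every cell $C$ found in Definition~\ref{algdef_cells} satisfies $|C|\le Q^{j-1}$ and $w(C,C)\ge\rho\pi(C)$. For every nonempty subset $Y$ of the final set $U$, fewer than $Q^3$ eigenvalues of $P_Y$ have absolute value greater than $\lambda$.
\end{lemma}
\begin{proof}
	The row sums of $(P_U)^i$ are at most $1$, so $|B_i(u)|\le Q^{j-1}/2$. This bounds $|C|$. Every $v\in C$ satisfies $w(\{v\},C)\ge\rho\pi(v)$, and summing gives the second inequality.

	Let $U$ be the final set and write $P=P_U$. Every set $B=B_i(u)\cup B_{i+1}(u)$ is deleted completely. Order its vertices by the time of deletion, so that $\sum_{v'\in B,\,v'>v}w(v,v')<\rho\pi(v)$ for all $v\in B$. For $g\in L^2(B,\pi)$, the Cauchy--Schwarz inequality gives
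	$$
	|\langle g,P_Bg\rangle|
	\le2\Bigl(\sum_{v<v'}w(v,v')g(v)^2\Bigr)^{1/2}\Bigl(\sum_{v<v'}w(v,v')g(v')^2\Bigr)^{1/2}
	\le2\sqrt\rho\,\|g\|^2.
	$$
	Hence $\|P_B\|\le2\sqrt\rho=\lambda^{2d}$. The same bound holds for the block of $P$ with rows $B_i(u)$ and columns $B_{i+1}(u)$.

	The trace of $P^\ell$ is a sum over closed walks $u=v_0,v_1,\dots,v_\ell=u$. We split it into two parts.

	First consider the walks with $v_i\in B_i(u)$ for all $i$. For a fixed $u$, their contribution is a diagonal entry of a product of $\ell$ such blocks, so it is at most $\lambda^{2d\ell}$. The choice of $\ell$ gives $\lambda^{-\ell}>\lambda^2Q\ge\sqrt Q$, and therefore $\lambda^{2d\ell}\le Q^{-d}\le1/n$. Summed over $u$, these walks contribute at most $1$.

	Next fix $i$ and consider the walks with $v_i\notin B_i(u)$. They contribute
	$$
	\sum_{u\in U}\ \sum_{v\in U\setminus B_i(u)}P^i(u,v)P^{\ell-i}(v,u)
	\le2Q^{1-j}\sum_{v\in U}\sum_{u\in U}P^{\ell-i}(v,u)
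	\le2Q^{1-j}|U|\le2Q.
	$$

	Thus $\tr P^\ell\le1+2Q(\ell+1)$. As $\ell$ is even and at most $\log_2Q$, the number of eigenvalues of $P$ with absolute value greater than $\lambda$ is at most
	$$
	\lambda^{-\ell}\tr P^\ell\le Q\,(1+2Q(\ell+1))<Q^3.
	$$
	By interlacing, passing from $P_U$ to $P_Y$ increases neither the number of eigenvalues above $\lambda$ nor the number below $-\lambda$.
\end{proof}

\subsection{Applying the Oracle}\label{Section_Oracle}
We use the notation of Definition~\ref{algdef_oracle}. By Lemma~\ref{Lemma_Eigen}, the vectors $a_v$ have at most $D$ coordinates. For every $x\in[0,1]^Y$, we have
\begin{equation}\label{eq_approx}
	\begin{gathered}
		\Lambda\le2D,\qquad\|z(x)\|\le2,\\
		\Bigl|z(x)_0-\sum_v\mu(v)x_v\Bigr|\le\lambda,\qquad
		|\psi(z(x))-\langle x,P_Yx\rangle_\mu|\le2\lambda.
	\end{gathered}
\end{equation}
Indeed, before rounding these bounds hold with the right sides $D$, $\sqrt2$, $0$ and $\lambda$. The first follows from $\|\varphi_i\|_{L^1(\mu)}\le1$. The second and fourth follow from $z(x)_i=\langle x,\varphi_i\rangle_\mu$, Bessel's inequality and the spectral theorem. Rounding changes each left side by $o(1)$.

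Consider the zonotopes
$$
Z=\{z(x)\mid x\in[0,1]^Y\},\qquad Z'=\Bigl\{\sum_{i=1}^ty_ib_i\Bigm| y\in[0,1]^t\Bigr\}.
$$
Call the sample \emph{good} if their Hausdorff distance is at most $\lambda$. We need both inclusions. One ensures that the query has a solution, and the other that every solution can be used.

\begin{lemma}\label{Lemma_Sample}
	The sample is good with probability at least $1-e^{-D}$.
\end{lemma}
\begin{proof}
	The support functions are
	$$
	h_Z(\theta)=\sum_v\max(\langle\theta,a_v\rangle,0),\qquad
	h_{Z'}(\theta)=\sum_i\max(\langle\theta,b_i\rangle,0).
	$$
	We have $\|b_i\|\le\|b_i\|_1=\Lambda/t\le2D/t$. So for a unit vector $\theta$, the value $h_{Z'}(\theta)$ is a sum of $t$ independent terms in $[0,2D/t]$, and its expectation is $h_Z(\theta)$. By Hoeffding's inequality, it deviates by more than $\lambda/3$ with probability at most
	$$
	2\exp\bigl(-\lambda^2t/(18D^2)\bigr)=2\exp(-\lambda^2D^2/18).
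	$$
	Take a $\lambda/(6D)$-net of the unit sphere with at most $(18D/\lambda)^D$ points. For large $n$, with probability at least $1-e^{-D}$, the deviation is at most $\lambda/3$ on the whole net. Both support functions are $2D$-Lipschitz, so they then differ by at most $\lambda$ on the whole sphere.
\end{proof}

\begin{lemma}\label{Lemma_Oracle}
	The oracle step runs in polynomial time. Its queries have length at most $Q^{C_0}$ for an absolute constant $C_0$. If the sample is good, the step either reports a correct $k$-obstruction or returns a set $X\subseteq Y$ with
	$$
	\pi(X)\ge\frac{\pi(Y)}{4k}\qquad\text{and}\qquad w(X,X)\le96k\lambda\,\pi(X).
	$$
\end{lemma}
\begin{proof}
	Condition \eqref{eq_query} concerns $t=Q^{12}$ unknown bits. It is specified by $O(tD)$ rational numbers of $O(\log n)$ bits each, and it can be checked in time polynomial in this description. Since $\log n\le Q$, the Cook--Levin theorem turns it into a formula of length $Q^{O(1)}$, with an absolute exponent. A solution is found by fixing the bits one at a time.

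	Assume that the sample is good. If $\|z\|\le2$ and $\|z'-z\|\le2\lambda$, then
	\begin{equation}\label{eq_lipschitz}
		|\psi(z')-\psi(z)|\le\|z'-z\|\,\|z'+z\|\le10\lambda.
	\end{equation}
	Every point of $Z'$ is within distance $\lambda$ of a subset sum of the $b_i$. To see this, round its coefficients independently at random, preserving their expectations. The expected squared error is at most $\frac14\sum_i\|b_i\|^2\le D^2/t\le\lambda^2$.

	Suppose that $I\subseteq Y$ is independent with $\mu(I)\ge1/k$. By \eqref{eq_approx}, the point $z=z(1_I)$ has $z_0\ge1/k-\lambda$ and $\psi(z)\le2\lambda$. Some subset sum $z'$ lies within distance $2\lambda$ of $z$, and it satisfies \eqref{eq_query} by \eqref{eq_lipschitz}. So if the query has no solution, then $\mu$ is a $k$-obstruction.

	Conversely, let $z'$ be any solution of the query. It lies in $Z'$, so the vector $x$ in step~4 exists. From \eqref{eq_query}, \eqref{eq_approx} and \eqref{eq_lipschitz} we get
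	$$
	\sum_v\mu(v)x_v\ge\frac1k-6\lambda\ge\frac1{2k},\qquad
	\langle x,P_Yx\rangle_\mu\le12\lambda+10\lambda+2\lambda=24\lambda.
	$$
	Hence $J(x)\ge1/(4k)$. After rounding,
	$$
	\frac1{\pi(Y)}\Bigl(\pi(X)-\frac{w(X,X)}{96k\lambda}\Bigr)=J(1_X)\ge\frac1{4k},
	$$
	which implies both inequalities.
\end{proof}

Until the proof of Theorem~\ref{TheoremReduction}, we assume that all samples are good and that no obstruction is reported.

\begin{corollary}\label{Corollary_Round}
	A round returns either a fine partition with at least a $7p$ fraction of the weight inside its cells, or a coloring with at most $c$ colors in which at most a $c^{-M}$ fraction of the weight is monochromatic.
\end{corollary}
\begin{proof}
	In the first case, Lemma~\ref{Lemma_Eigen} shows that the partition is fine and that $\sum_Cw(C,C)\ge\rho\lambda=7p$.

	In the second case, the sets $X$ are disjoint, so by Lemma~\ref{Lemma_Oracle} they contain total weight at most $96k\lambda$. The last color consists of the removed cells, the vertices of measure zero, and the final set $Y$. The cells have measure less than $\lambda$, and $\pi(Y)\le(1-1/(4k))^{c-1}\le\lambda$. The monochromatic weight is therefore at most $96k\lambda+2\lambda\le100k\lambda\le c^{-M}$.
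\end{proof}

\subsection{Reweighting}\label{Section_Reweighting}
\begin{lemma}\label{Lemma_Reweight}
	Definition~\ref{algdef_reweight} stops after $O(\log n)$ rounds. The coloring $f$ has at most $n^{\eps_j/3}$ colors, and $L\le b/p$. Every edge $\{u,v\}$ of $K[W]$ with $f(u)=f(v)$ satisfies
	$$
	|\{\omega\in[L]\mid u_\omega=v_\omega\}|\ge b\ge pL.
	$$
	In particular, $f$ is proper if $L=0$.
\end{lemma}
\begin{proof}
	The weights are integers of size at most $2^b\le2n$. Their sum is at most $n^3$ at the start and at least $1$ before every round. By Corollary~\ref{Corollary_Round}, a partition multiplies the sum by at most $1-7p/2$, and a coloring multiplies it by at most $c^{-M}$.

	Looking at the moment before the last partition, we get $L\le1+6\ln n/(7p)\le b/p$. In the same way, the number $L'$ of colorings satisfies $c^{M(L'-1)}\le n^3$. So $f$ has at most $c^{L'}\le c\,n^{3/M}\le n^{\eps_j/3}$ colors.

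	An edge with $f(u)=f(v)$ is never properly colored. Its weight ends at $0$, so it has been halved $b$ times.
\end{proof}

\subsection{Applying the Ramsey-Type Lemma}\label{Section_Hashing}
\begin{lemma}\label{Lemma_Hash}
	Definition~\ref{algdef_hash} runs in polynomial time and produces at most $n^{\eps_j/3}$ classes. Let $u$ and $v$ be in the same class, with tuple $(\omega_1,\dots,\omega_r)$. If $u$ and $v$ agree in at least $pL$ coordinates, then $u_{\omega_i}=v_{\omega_i}$ for some $i\in[r]$.
\end{lemma}
\begin{proof}
	Fix a tuple $R$ and a vertex $u$. For given $S$ and $T$, at most $n^\eta$ vectors $y$ satisfy \eqref{eq_list}, because the corresponding subsets of $N_u(S)$ are disjoint. So the list of $u$ has at most $(2L+2)^{r_j}n^\eta$ entries.

	Choose $g_1,\dots,g_r\in\mathcal H_q$ independently at random. A fixed entry satisfies \eqref{eq_collision} with probability at most
	$$
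	q^{-|T|}\le n^{-\frac{\eps_j}{6r}\cdot\frac{pr}2}=n^{-2\eta}.
	$$
	Since $L=O(\log n)$, the vertex $u$ is safe with probability at least $1/2$. By averaging, every required batch exists, and there are at most $1+\log_2n$ batches for each tuple. The number of classes is at most
	$$
	r_jL^{r_j}\cdot(1+\log_2n)\cdot2^{r_j}n^{\eps_j/6}\le n^{\eps_j/3}.
	$$
	All searches take polynomial time, because $2^L$ and $|\mathcal H_q|^{r_j}$ are polynomial in $n$.

	Now let $A$ be the set of coordinates in which $u$ and $v$ agree, with $|A|\ge pL$. As $R=R(v)$, Lemma~\ref{Lemma_Ramsey} gives $S\subseteq A$ and $T\subseteq[r]$ with $|S|\le r_j$, $|T|\ge pr/2$ and
	$$
	|N_v(S\cup R_T)|\ge n^{-\eta}|N_v(S)|.
	$$
	Since $S\subseteq A$, we have $N_v(S)=N_u(S)$. So the pair $(T,(v_{\omega_i})_{i\in T})$ is on the list of $u$. The two vertices are in the same class, so $g_i(v_{\omega_i})=g_i(u_{\omega_i})$ for all $i$. Because $u$ is safe, \eqref{eq_collision} fails for this pair. Hence $v_{\omega_i}=u_{\omega_i}$ for some $i\in T$.
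\end{proof}

\subsection{Combining the Estimates}\label{Section_Combined}
\begin{proposition}\label{Prop_Color}
	If $|W|\le Q^j$, then $\Color(W,j)$ returns a proper coloring of $K[W]$ with at most $n^{\eps_j}$ colors.
\end{proposition}
\begin{proof}
	We use induction on $j$. The case $j=0$ is clear, and the case $L=0$ is part of Lemma~\ref{Lemma_Reweight}. Otherwise, all cells have size at most $Q^{j-1}$, so the induction hypothesis applies to them. By Lemmas~\ref{Lemma_Reweight} and~\ref{Lemma_Hash}, the number of colors is at most
	$$
	n^{\eps_j/3}\cdot n^{\eps_j/3}\cdot(n^{\eps_{j-1}})^{r_j}=n^{\eps_j}.
	$$

	Let $\{u,v\}$ be an edge whose ends have the same class and the same value of $f$. By Lemma~\ref{Lemma_Reweight}, they agree in at least $pL$ coordinates. By Lemma~\ref{Lemma_Hash}, they lie in a common cell of partition $\omega_i$ for some entry $\omega_i$ of their common tuple. This cell is colored properly, so $f_{\omega_i}(u)\ne f_{\omega_i}(v)$.
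\end{proof}

\begin{proofof}{Theorem~\ref{TheoremReduction}}
	Run $\Color(W,d)$. As long as all samples are good, each call takes polynomial time apart from its $O(n\log n)$ recursive calls. The depth is the constant $d$, so the total time is bounded by a fixed polynomial. We stop the algorithm if it exceeds this bound.

	There are polynomially many oracle steps. By Lemma~\ref{Lemma_Sample}, all of their samples are good with probability at least $1-n^{O(1)}e^{-Q^3}\ge1-n^{-2}$. In that case, a reported obstruction is correct by Lemma~\ref{Lemma_Oracle}. If none is reported, Proposition~\ref{Prop_Color} gives the coloring. Every query has length at most $Q^{C_0}\le n^\delta$.
\end{proofof}

\begin{proofof}{Theorem~\ref{TheoremShort}}
	Apply Theorem~\ref{TheoremReduction} with $W=V(K)$. A $k$-colorable graph has no $k$-obstruction.
\end{proofof}

\begin{proofof}{Theorem~\ref{TheoremMain}}
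	Let $k=|V(G)|$. Graphs of bounded size are handled by exhaustive search. For all others, Theorem~\ref{TheoremShort} solves the search version. It also solves the decision version: answer Yes exactly if the output is a proper coloring with at most $n^\eps$ colors. Since $\delta$ is arbitrary, both versions have short queries, and Lemma~\ref{Lemma_Self} applies.
\end{proofof}

\appendix
\section{Generalizations}
The hardness results of \cite{OAI26,Mey26} also cover the task of finding an independent set of constant density. Our result has a similar extension, and it only needs the promise that one large independent set exists.

\begin{theorem}\label{TheoremIndependent}
	For all $\alpha,\eps\in(0,1)$, the following problem has short queries. In particular, it is not NP-hard unless $\NP=\RP$.
	\begin{description}
		\item[Input:] A graph $K$ on $n$ vertices with an independent set of size at least $\alpha n$
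		\item[Output:] An independent set of size at least $\min(\alpha n,n^{1-\eps})$
	\end{description}
\end{theorem}
\begin{proof}
	We may assume that $n$ is large. Let $k=\lceil2/\alpha\rceil$ and give every vertex the capacity $y(v)=1$. Apply Theorem~\ref{TheoremReduction}, with $\eps/2$ in place of $\eps$, to $W=\{v\mid y(v)>0\}$. If it returns an obstruction $\mu$, subtract from $y$ the largest multiple $\tau\mu$ that keeps $y$ nonnegative, and repeat.

	Each repetition removes a vertex from $W$, so there are at most $n+1$ calls. With probability at least $2/3$, all of them are correct, and the last one returns a coloring. Each obstruction has a common denominator of $O(\log n)$ bits, so the capacities keep polynomial bit length.

	The multipliers $\tau$ add up to at most $n$. An independent set $I$ with $|I|\ge\alpha n$ therefore loses capacity at most $n/k\le\alpha n/2$. Hence the final set $W$ has at least $\alpha n/2$ vertices. Its largest color class has size at least $\alpha n^{1-\eps/2}/2\ge n^{1-\eps}$.
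\end{proof}

This limits the PCPs that one would use to prove polynomial hardness. Following \cite{BGS98}, a nonadaptive verifier has \emph{constantly many free bits} if, for each outcome of its coins, it accepts at most a constant number $F$ of answer strings, and these can be listed in polynomial time. The number of queries is not restricted.

\begin{corollary}
	Suppose that SAT on inputs of length $N$ has a PCP verifier with $O(\log N)$ coins, constantly many free bits, constant completeness $\kappa>0$ and soundness error $N^{-\gamma}$ for a constant $\gamma>0$. Then $\NP=\RP$.
\end{corollary}
\begin{proof}
	Let $m$ be the number of coin outcomes. We may assume $m\ge N$, $F\ge2$ and $\gamma<1$. Form the graph of \cite{FGLSS96}. Its vertices are the pairs of a coin outcome and an accepted answer string, and two vertices are adjacent if they disagree on a position of the proof. Its independence number is the largest number of coin outcomes on which a single proof is accepted. Add vertices adjacent to all others until there are exactly $n=Fm$ vertices. Then $n\le N^a$ for a constant $a\ge1$.

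	For a satisfiable formula, the graph has an independent set of size at least $(\kappa/F)n$. For an unsatisfiable one, every independent set has size at most $\max(1,mN^{-\gamma})\le n^{1-\gamma/a}$. So the problem of Theorem~\ref{TheoremIndependent} with $\alpha=\kappa/F$ and $\eps=\gamma/(2a)$ is NP-hard.
\end{proof}

Our reduction uses that the constraints are binary: the weight of the monochromatic edges is a quadratic form, and a pair inside a cell is a whole constraint. For 2-colorings of 3-uniform hypergraphs, the first property still holds but the second does not. We have no proof for this case.

\begin{conjecture}
	For every $\eps>0$, the problem of coloring a 2-colorable 3-uniform hypergraph on $n$ vertices with $\max(2,n^\eps)$ colors has short queries.
\end{conjecture}

\end{document}
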